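# $q,t$-Fuß-Catalan numbers for wreath products, and counterexamples in types $D$, $E$ and $H$

Claude

*Autonomous unpublished manuscript*

**Abstract.** The $q,t$-Fuß-Catalan numbers of a reflection group count the minimal generators of the $m$-th power of the ideal of determinantal polynomials. We compute them for the groups $G(r,1,n)$, for all $r\ge 2$, $n$ and $m$, as generating functions of lattice paths. This proves the conjectures of C. Stump and M. Haiman for these groups, in particular in type $B$. We then show that the conjectures hold in type $D_4$, fail in type $D_n$ for all $n\geq5$ and all $m$, and fail in types $H_3,H_4,E_7,E_8$ for all large $m$.

## 1. Introduction

M. Haiman proved that the $m$-th power of the ideal of diagonally alternating polynomials for the symmetric group has Fuß-Catalan many minimal generators [Hai2]. In [St], C. Stump used the same construction to define polynomials $\operatorname{Cat}^{(m)}(W;q,t)$ for every complex reflection group $W$. For $W$ well-generated, with degrees $d_1,\dots,d_\ell$ and Coxeter number $h$, he conjectured that their value at $q=t=1$ is
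$$\operatorname{Cat}^{(m)}(W)=\prod_{i=1}^{\ell}\frac{d_i+mh}{d_i}.$$
He also predicted the specializations $t=q^{-1}$ and $t=1$, asked for statistics describing the whole polynomial, and settled the dihedral and cyclic groups. For Weyl groups and $m=1$, the count is equivalent to a conjecture of M. Haiman [Hai3, Conjecture 7.2.5] on I. Gordon's quotient of the diagonal coinvariants [Gor].

The strongest later result known to us is due to A. Oblomkov [Obl]. Using quiver varieties, he obtained a localization formula in type $B_n$ for $m\ge m_0(n)$, where $m_0(n)$ is not effective. In that range he deduced the count and the specialization $t=q^{-1}$. He also proposed a lattice path model in type $B$. We have not compared his statistics with ours, and we claim no priority for the form of the answer in that type.

We remove the restriction on $m$, pass from $B_n$ to all groups $G(r,1,n)$, and prove a positive combinatorial formula. We also prove the specialization $t=1$ in type $B$. On the other hand, the conjectures turn out to be false in general. Already for $D_5$ and $m=1$ there are $184$ minimal generators instead of $182$. Among the irreducible real groups, only for $F_4$ and $E_6$ do we leave undecided whether the conjectures hold for all $m$.

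Section 2 fixes notation and recalls the conjectures.

In Section 3, we prove the specialization $t=1$ for all Weyl groups, with symbolic powers in place of ordinary powers (Theorem 3.1).

In Section 4, we prove the formula for $G(r,1,n)$ (Theorem 4.1) and deduce the conjectures for these groups (Corollary 4.2).

Section 5 settles type $D$ (Theorem 5.1), and Section 6 treats $H_3,H_4,E_7$ and $E_8$ by means of rational Cherednik algebras (Theorem 6.1). The appendix checks the failure in type $D_5$ by hand.

## 2. Background on $q,t$-Fuß-Catalan numbers

Let $W$ act diagonally on $S=\mathbb C[V\oplus V^*]=\mathbb C[\mathbf x,\mathbf y]$. Put $\mathfrak m=\langle\mathbf x,\mathbf y\rangle$, $R=S^W$ and $R_+=R\cap\mathfrak m$. Let $A$ be the space of polynomials on which $W$ acts by $\det$. Write $A^m$ for the span of all $m$-fold products of its elements, and put $\mathcal A=SA$. Following [St], $\operatorname{Cat}^{(m)}(W;q,t)$ is the bigraded Hilbert series of
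$$M^{(m)}(W)=\mathcal A^m/\mathfrak m\mathcal A^m\cong A^m/R_+A^m .$$
Let $N$ be the number of reflections and $N^*$ the number of reflecting hyperplanes.

For crystallographic $W$, the *extended Shi arrangement* consists of the hyperplanes $\alpha=k$ with $\alpha\in\Phi^+$ and $-m<k\le m$. Its *positive regions* are those in the dominant chamber, and there are $\operatorname{Cat}^{(m)}(W)$ of them [Ath]. The *coheight* of a region is $mN$ minus the number of these hyperplanes separating it from the open fundamental alcove $C$.

**Conjecture 2.1** (C. Stump; part (iv) for $m=1$ is due to M. Haiman). *Let $W$ be well-generated.*

(i) $\dim M^{(m)}(W)=\operatorname{Cat}^{(m)}(W)$.

(ii) $q^{mN}\operatorname{Cat}^{(m)}(W;q,q^{-1})=q^{mN^*}\operatorname{Cat}^{(m)}(W;q^{-1},q)=\prod_i [d_i+mh]_q/[d_i]_q$.

(iii) *For crystallographic $W$, $\operatorname{Cat}^{(m)}(W;q,1)$ counts the positive regions by coheight.*

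(iv) *For real $W$, the surjection of [St, Section 4] from the twisted generalized diagonal coinvariants onto $\operatorname{gr}L_{m+1/h}(\mathrm{triv})$ is injective on invariants.*

Each of (ii) and (iii) implies (i). The two spaces of invariants in (iv) have dimensions $\dim M^{(m)}(W)$ and $\operatorname{Cat}^{(m)}(W)$ [St, BEG2], so (iv) is equivalent to (i).

For real $W$ we also use the *symbolic powers*, studied by O. Kivinen [Kiv2],
$$J^{(m)}=\bigcap_{\alpha\in\Phi^+}\langle\alpha(\mathbf x),\alpha(\mathbf y)\rangle^m .$$
Let $A^{(m)}\supseteq A^m$ be the $\det^m$-isotypic component of $J^{(m)}$, and put
$$\widehat M^{(m)}(W)=A^{(m)}/(A^{(m)}\cap\mathfrak mJ^{(m)}).$$
If $A^m=A^{(m)}$, then $\widehat M^{(m)}(W)$ is a quotient of $M^{(m)}(W)$.

We write $a_+=\max(a,0)$. The following lemma is used throughout.

**Lemma 2.2.** *Let $B$ be a polynomial ring, $\alpha\in B$ a nonzero linear form, $\Lambda$ a lattice and $0\ne\gamma\in\Lambda$. Put $\mathfrak p=\langle\alpha,1-u^\gamma\rangle\subset B[\Lambda]$, and let $F=\sum F_\mu u^\mu\in\mathfrak p^m$.*

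(a) *If the support of $F$ meets $\lambda+\mathbb Z\gamma$ only within $d+1$ consecutive points, then $\alpha^{(m-d)_+}$ divides $F_\lambda$.*

(b) *Let $s$ act on $B$ as a reflection negating $\alpha$, and on $\Lambda$ as an affine reflection reversing each line $\mu+\mathbb Z\gamma$. If $sF=(-1)^{m+1}F$, then $F\in\mathfrak p^{m+1}$.*

*Proof.* The part of $F$ on the line lies in $\mathfrak p^m$. Up to a monomial it equals $\sum_{j\le d}G_j(1-u^\gamma)^j$ with $G_j\in B$, and $\alpha^{(m-j)_+}$ divides $G_j$. This gives (a). Part (b) holds because $s$ acts on $\mathfrak p^m/\mathfrak p^{m+1}$ by $(-1)^m$. ∎

## 3. The specialization $t=1$ for symbolic powers

**Theorem 3.1.** *Let $W$ be an irreducible Weyl group. The Hilbert series of $\widehat M^{(m)}(W)$ with respect to the degree in $\mathbf x$ counts the positive regions by coheight. In particular, $\dim\widehat M^{(m)}(W)=\operatorname{Cat}^{(m)}(W)$.*

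The dimension statement is the spherical counterpart of a theorem of P. Boixeda Alvarez and I. Losev [BL, Theorem 1.2]. Our use of alcoves is modelled on their upper bound, which in turn follows [BBSV].

Let $\Lambda$ be the coroot lattice. In $\mathbb C[\mathbf x][\Lambda]$, put $\mathfrak p_\alpha=\langle\alpha(\mathbf x),1-u^{\alpha^\vee}\rangle$ and $\tilde J=\bigcap_{\alpha>0}\mathfrak p_\alpha^m$. Let $k_\alpha(\lambda)$ be the number of hyperplanes $\alpha=j$, $j\in\mathbb Z$, which strictly separate $\lambda$ from $C$, and put
$$\delta_\lambda=\prod_{\alpha>0}\alpha(\mathbf x)^{(m-k_\alpha(\lambda))_+}.$$
The Bruhat order on $\Lambda$ is generated by the rule that reflecting a point in a separating hyperplane lowers it. The proof of the theorem rests on the following known result.

**Proposition 3.2** (M. Goresky, R. Kottwitz, R. MacPherson; O. Kivinen). *For each $\lambda\in\Lambda$ there is $b_\lambda\in\tilde J$, homogeneous in $\mathbf x$, which equals $\delta_\lambda u^\lambda$ plus terms that are lower in the Bruhat order.*

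Indeed, let $X$ be the affine Springer fiber of $t^mz$ in the affine Grassmannian, with $z$ regular semisimple. By [Kiv1, Theorem 1.1], localization to the fixed points, followed by multiplication by $\prod_{\alpha>0}\alpha^m$, identifies the equivariant Borel–Moore homology of $X$ with $\tilde J$. By [GKM], $X$ meets the Iwahori orbit of $\lambda$ in an affine space. The weights $\pm\alpha$ together occur $\min(m,k_\alpha(\lambda))$ times in its tangent space at $\lambda$. The class of its closure is $\pm b_\lambda$.

*Proof of Theorem 3.1.* Let $p\in C$. The points of $\lambda+\mathbb Z\alpha^\vee$ nearer to $p$ than $\lambda$ are the reflections of $\lambda$ in the $k_\alpha(\lambda)$ separating hyperplanes. Suppose that $F\in\tilde J$ is supported on $\lambda$ and on points nearer to $p$. Lemma 2.2(a) gives
$$\delta_\lambda\mid F_\lambda,\qquad\text{and}\qquad \alpha\delta_\lambda\mid F_\lambda\ \text{ if }F\in\mathfrak p_\alpha^{m+1}\text{ and }k_\alpha(\lambda)\le m. \tag{1}$$
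Order $\Lambda$ by the distance from a fixed generic point of $C$. This refines the Bruhat order. By (1), the $b_\lambda$ form a $\mathbb C[\mathbf x]$-basis of $\tilde J$, hence a basis of $Y=\tilde J/\langle\mathbf x\rangle\tilde J$.

Let the affine Weyl group act on $\tilde J$ by its natural action twisted by $\det^m$. Let $s_0,\dots,s_\ell$ be its simple reflections and $\alpha_0,\dots,\alpha_\ell$ the simple affine roots. The substitution $u^\lambda\mapsto e^{\lambda(\mathbf y)}$ identifies the completion of $\tilde J$ at $\mathbf x=0,u=1$ with that of $J^{(m)}$ at the origin. Therefore, compatibly with the degree in $\mathbf x$,
$$\widehat M^{(m)}(W)\cong Y\Big/\sum_i(1-s_i)Y .$$
If $\alpha_i(\mu)<-m$, then $s_i$ carries $\delta_{s_i\mu}$ to $\pm\delta_\mu$. Thus
$$r_{i,\mu}:=(1-s_i)b_{s_i\mu}=\pm b_\mu+\text{lower terms}.$$

*The $r_{i,\mu}$ span $(1-s_i)Y$.* Let $F\in\tilde J$ satisfy $s_iF=-F$. We use induction on the largest distance of a point of its support from a generic point of the wall $\alpha_i=0$ of $C$. The farthest points are $\nu$ and $\mu=s_i\nu$, say with $\alpha_i(\nu)\ge0$. We apply (1) with $p$ close to that point of the wall.

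If $\alpha_i(\nu)>m$, subtracting a suitable $(1-s_i)(fb_\nu)$ with $f\in\mathbb C[\mathbf x]$ removes the term at $\mu$. By anti-invariance it also removes the term at $\nu$. Otherwise, let $\alpha$ be the linear part of $\alpha_i$. Then $F\in\mathfrak p_\alpha^{m+1}$ by Lemma 2.2(b). By (1), subtracting multiples of $\alpha b_\mu$ and $\alpha b_\nu$ removes both terms. We then apply $(1-s_i)/2$. The class in $Y$ has not changed, and the induction continues.

*One $r_{i,\mu}$ for each $\mu$ suffices.* Suppose that $\alpha_i(\mu),\alpha_j(\mu)<-m$ with $i\ne j$. Then $W'=\langle s_i,s_j\rangle$ is finite, and all its positive roots exceed $m$ at the lowest point $\nu$ of $W'\mu$. Hence
$$\sum_{w\in W'}\det(w)\,wb_\nu=\pm b_\mu+\text{lower terms}.$$
This element lies in both $(1-s_i)Y$ and $(1-s_j)Y$. It follows that $r_{i,\mu}$ and $r_{j,\mu}$ agree, up to sign, modulo relations $r_{i,\mu'}$ and $r_{j,\mu'}$ with $\mu'<\mu$. By induction, $\widehat M^{(m)}(W)$ has the basis $\{b_\lambda:\lambda\in\Sigma\}$, where
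$$\Sigma=\{\lambda\in\Lambda:\alpha_i(\lambda)\ge-m\text{ for }0\le i\le\ell\}.$$

By [Ath, Section 4], $\Sigma$ has as many elements as there are positive regions. Let $w_\lambda$ be the shortest element with $w_\lambda(0)=\lambda$. Then $\lambda\mapsto w_\lambda^{-1}C$ is a bijection from $\Lambda$ onto the dominant alcoves. The element $w_\lambda^{-1}$ carries the hyperplanes counted by $k_\alpha(\lambda)$ to the hyperplanes $\beta=1,\dots,k_\alpha(\lambda)$ for some $\beta\in\Phi^+$. So the region containing $w_\lambda^{-1}C$ has coheight $\deg\delta_\lambda$.

Moreover, $\lambda\in\Sigma$ if and only if all walls of $w_\lambda^{-1}C$ that separate it from $C$ belong to the Shi arrangement. An alcove of minimal length in a given region has this property. Thus $\Sigma$ maps onto the positive regions, hence bijectively. ∎

## 4. $q,t$-Fuß-Catalan numbers for the groups $G(r,1,n)$

Let $\mathcal P_n^{(m)}$ be the set of integer sequences $a=(a_1,\dots,a_n)$ with
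$$a_1\le m,\qquad a_{i+1}\le a_i+m,\qquad a_n\ge0 .$$
With $b_i=mi-a_i$, these conditions read $0\le b_1\le\dots\le b_n\le mn$. So $\mathcal P_n^{(m)}$ encodes the $\binom{(m+1)n}{n}$ lattice paths in an $n\times mn$ rectangle. Define
$$\begin{aligned}
\operatorname{inv}(a)&=\#\{i<j:\ 1\le a_i-a_j\le m\},\\
\operatorname{dinv}(a)&=\operatorname{inv}(a)+\textstyle\sum_{i<j}(m-|a_i-a_j|)_+,\\
\operatorname{qstat}(a)&=\operatorname{dinv}(a)+\textstyle\sum_i\max(0,\ m-a_i,\ m-ra_i),\\
\operatorname{tstat}(a)&=\operatorname{dinv}(a)+\textstyle\sum_i\max(0,\ (r-1)a_i,\ ra_i-m).
\end{aligned}$$
As in the treatment of cyclic groups in [St], we normalize the action so that $x$ and $y^{r-1}$ are determinantal when $n=1$.

**Theorem 4.1.** *For all $r\ge2$ and $m,n\ge1$,*
$$\operatorname{Cat}^{(m)}(G(r,1,n);q,t)=\sum_{a\in\mathcal P_n^{(m)}}q^{\operatorname{qstat}(a)}t^{\operatorname{tstat}(a)} .$$

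**Corollary 4.2.** *Parts (i) and (ii) of Conjecture 2.1 hold for $G(r,1,n)$, and all four parts hold for $B_n$, for all $m$.*

For example, $n=2$ and $m=1$ give
$$q^{r+2}+q^3t+qt^{r-1}+q^2t^r+qt^{2r-1}+t^{3r-2}.$$
This agrees with the computations in [St], whose Table 4 has $q$ and $t$ interchanged.

### 4.1. Products of alternating polynomials

We filter polynomials by their extreme weights, as is done for Coulomb branches. In type $A$, arguments close to Proposition 4.3 appear in [GKO] and [Cav].

Put $c=xy$ and $u=x^{-r}$. For $k\ge0$ and $v\in\mathbb Z$, let
$$g_k(v)=\max(0,(r-1)v,rv-k),\qquad e_{k,v}=x^ku^vc^{g_k(v)},\qquad P_k=\bigoplus_v\mathbb C[c]\,e_{k,v}.$$
We call $v$ the *level*. The slope $g_k(v)-g_k(v-1)$ is $0$ for $v\le0$, is $r-1$ for $1\le v\le k$, and is $r$ for $v>k$. We have $P_0=\mathbb C[x^r,xy,y^r]$, $P_1=P_0x+P_0y^{r-1}$ and $P_kP_l=P_{k+l}$.

We say that $F\in P_k^{\otimes n}$ *vanishes to order $m$* if, for all $i<j$,
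$$F/(x_1\cdots x_n)^k\in\langle c_i-c_j,u_i-u_j\rangle^m\subset\mathbb C[\mathbf c,\mathbf u^{\pm1}].$$
Let $A(m,k)$ be the space of such $F$ on which $\mathcal S_n$ acts by $\operatorname{sgn}^m$. Then $A(1,k)=\bigwedge^nP_k$. For $G(r,1,n)$ we have $R=A(0,0)$ and $A=A(1,1)$.

Write $F=\sum_{\mu\in\mathbb Z^n}F_\mu(\mathbf c)\,e_{k,\mu}$, where $e_{k,\mu}=e_{k,\mu_1}\otimes\dots\otimes e_{k,\mu_n}$. From now on $\lambda\in\mathbb Z^n$ is weakly increasing. Let $n_v$ be the multiplicity of $v$ in $\lambda$, let $\mathcal S_\lambda$ be its stabilizer, and put $B_\lambda=\mathbb C[\mathbf c]^{\mathcal S_\lambda}$. Fix a total order on these $\lambda$ which refines the order by Euclidean norm.

We say that $F$ has *shape at most $\lambda$* if every point of its support, once sorted, is at most $\lambda$. If such an $F$ vanishes to order $m$, Lemma 2.2(a) gives
$$F_\lambda=\operatorname{lc}_\lambda(F)\cdot\prod_{i<j}(c_j-c_i)^{(m-\lambda_j+\lambda_i)_+}\tag{2}$$
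for a polynomial $\operatorname{lc}_\lambda(F)$, the *leading coefficient*. It lies in $B_\lambda$ if $F\in A(m,k)$.

Call $F$ *$\lambda$-bounded* if its support lies in the convex hull of $\mathcal S_n\lambda$. Then $F$ has shape at most $\lambda$. The product of a $\lambda'$-bounded and a $\lambda''$-bounded element is $(\lambda'+\lambda'')$-bounded. Its term at $\lambda'+\lambda''$ is the product of the terms at $\lambda'$ and $\lambda''$, since a vertex of a Minkowski sum decomposes uniquely.

For $1\le a\le m$, put $\pi_a(v)=\lfloor(v+a-1)/m\rfloor$ and $k_a=\pi_a(k)$.

**Proposition 4.3.** *We have $A(m,k)=A(1,k_1)\cdots A(1,k_m)$. Every element of $B_\lambda$ is the leading coefficient of a $\lambda$-bounded element of this space.*

*Proof.* Exactly one $\pi_a$ increases in passing from $v-1$ to $v$. Comparing slopes gives $e_{k,v}=\prod_ae_{k_a,\pi_a(v)}$. Also, $\pi_a(v)=\pi_a(v')$ holds for exactly $(m-|v-v'|)_+$ values of $a$.

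Antisymmetrizing a single term gives a $\pi_a\lambda$-bounded element of $A(1,k_a)$ with any prescribed leading coefficient $f_a\in B_{\pi_a\lambda}$. By the two identities above, the product of such elements has leading coefficient $f_1\cdots f_m$. The rings $B_{\pi_a\lambda}$ together contain all power sums $\sum_{\lambda_i\ge v}c_i^p$, so they generate $B_\lambda$. Induction on the shape finishes the proof. ∎

In particular, $A^m=A(m,m)$.

### 4.2. Relations

Let $\mathfrak n^+=P_0\cap\langle y\rangle$ and $\mathfrak n^-=P_0\cap\langle x\rangle$. A $\mathbb C[c]$-basis of $\mathfrak n^+P_k$ is obtained from that of $P_k$ by replacing $e_{k,v}$ with $c\,e_{k,v}$ for $v\le k$. For $\mathfrak n^-P_k$ one does so for $v\ge0$.

Let $U^\pm(m,k)$ be the space of tuples $(F^1,\dots,F^n)$ in $P_k^{\otimes n}$ such that

- each $F^i$ vanishes to order $m$,
- the $i$-th tensor factor of $F^i$ lies in $\mathfrak n^\pm P_k$, and
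- $\sigma F^i=\operatorname{sgn}(\sigma)^mF^{\sigma(i)}$ for $\sigma\in\mathcal S_n$.

Let $U_0^\pm(m,k)$ be the subspace spanned by the tuples $(\rho(x_i,y_i)F)_i$ with $\rho\in\mathfrak n^\pm$ and $F\in A(m,k)$. For a tuple in $U_0^\pm(m,k)$ we have
$$F^1+\dots+F^n\in A(0,0)_+\,A(m,k).\tag{3}$$

Let $D_\lambda^+$ be the $B_\lambda$-module of vectors $f\in\mathbb C[\mathbf c]^n$ such that

(a) $\sigma f_i=f_{\sigma(i)}$ for $\sigma\in\mathcal S_\lambda$,

(b) $c_i-c_j$ divides $f_i-f_j$ whenever $|\lambda_i-\lambda_j|\le m$,

(c) $c_i$ divides $f_i$ whenever $\lambda_i\le k$.

Define $D_\lambda^-$ in the same way, with $\lambda_i\ge0$ in (c). If a tuple in $U^\pm(m,k)$ has shape at most $\lambda$, then its *leading vector* $(\operatorname{lc}_\lambda F^i)_i$ lies in $D^\pm_\lambda$. Here (b) follows by applying both parts of Lemma 2.2 to $F^i-F^j$.

Suppose that $f\in D_\lambda^+$ vanishes on all levels below $v=\lambda_i$. Then

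$(*)$ $f_i$ is invariant under the stabilizer of $i$ in $\mathcal S_\lambda$, is divisible by $\prod_{v-m\le\lambda_j<v}(c_i-c_j)$, and is divisible by $c_i$ if $v\le k$.

The invariants of this stabilizer have the $B_\lambda$-basis $1,c_i,\dots,c_i^{n_v-1}$. Clearing one level at a time, we see that $D_\lambda^+$ is generated by the vectors
$$\phi^{v,p}_i=\begin{cases}c_i^p\prod_{v-m\le\lambda_j<v}(c_i-c_j)&\text{if }\lambda_i\ge v,\\0&\text{otherwise,}\end{cases}$$
where $p\ge0$, and $p\ge1$ if $v\le k$. These are familiar logarithmic derivations. The sums of their entries are of the kind that present the cohomology of regular nilpotent Hessenberg varieties [AHHM, AHMMS].

**Proposition 4.4.** *Let $0\le k\le m$. Every vector in $D_\lambda^\pm$ is the leading vector of a $\lambda$-bounded tuple in $U_0^\pm(m,k)$. Consequently $U^\pm(m,k)=U_0^\pm(m,k)$.*

*Proof.* *Step 1: $U^\pm(1,k)=U_0^\pm(1,k)$ for $k=0,1$.* Write $\mathfrak n=\mathfrak n^\pm$. Passing to $F^1$ identifies these two spaces with the kernel and the image in the Koszul complex
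$$\mathfrak n\otimes{\textstyle\bigwedge^n}P_k\longrightarrow\mathfrak nP_k\otimes{\textstyle\bigwedge^{n-1}}P_k\longrightarrow\mathfrak nP_{2k}\otimes{\textstyle\bigwedge^{n-2}}P_k .$$
The free $P_0$-module $P_0\otimes P_k$ has a basis consisting of $1$ (if $k=0$) or of $x,y^{r-1}$ (if $k=1$), together with elements that map to zero in $P_k$. So it suffices to consider the Koszul complex on these one or two elements.

The only point to check is the following. If $xa=y^{r-1}b$ with $a,b\in\mathfrak nP_1$, then $(a,b)=(y^{r-1}f,xf)$ with $f\in\mathfrak n$. Clearly such an $f$ exists in $P_0$. It is divisible by $y$ if $b$ is, and by $x$ if $a$ is. Hence $f\in\mathfrak n$.

In the remaining steps we treat the sign $+$. They use only that $g_k$ is convex with a corner at $k$. Since $g_k$ also has a corner at $0$, reversing the order of the levels gives the sign $-$.

*Step 2: the case $m=1$.* Fix $i$, put $v=\lambda_i$, and drop $k$ from $g_k$ and $e_{k,v}$. By Step 1, it suffices to find a $\lambda$-bounded tuple in $U^+(1,k)$ whose leading vector vanishes below level $v$ and has a prescribed entry $f_i$ satisfying $(*)$.

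Expand the required coefficient $F^i_\lambda$, given by (2), in the monomials
$$c_i^p\prod_{j\ne i}(c_j-c_i)^{p_j}.$$
Here $p\ge1$ if $v\le k$, and $p_j\ge1$ if $\lambda_j\in\{v-1,v\}$. By alternation, each level contains at most one $j$ with $p_j=0$. For such $j$, put $\kappa_j=e_{\lambda_j}/e_{\lambda_j-1}$ if $\lambda_j>v$, and $\kappa_j=e_{\lambda_j}/e_{\lambda_j+1}$ if $\lambda_j<v-1$. Replace the monomial by
$$\Theta=e_\lambda\,c_i^p\prod_{j\ne i}(c_j-c_i)^{p_j}\prod_{j:\,p_j=0}\left(1-\frac{\kappa_j(x_i,y_i)}{\kappa_j(x_j,y_j)}\right).$$
This vanishes on $(c_i,u_i)=(c_j,u_j)$ for every $j\ne i$.

Consider a term in the expansion of the last product which uses $a$ indices of level above $v$ and $b$ indices of level below $v-1$. Its factors in positions $j\ne i$ lie in $P_k$. Its $i$-th factor has level $v'=v+a-b$. The levels used are distinct and $g$ is convex, so the exponent of $c_i$ is at least
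$$p+g(v+a)-\big(g(v-1)-g(v-1-b)\big)\ \ge\ p+g(v').$$
The last inequality compares the $b$ slopes ending at $v-1$ with the $b$ slopes ending at $v+a$. It is strict if $v'\le k<v$, because of the corner at $k$. Thus the $i$-th factor always lies in $\mathfrak n^+P_k$.

The exponent of this term arises from $\lambda$ by unit transfers. First move a unit to position $i$ from each of the $a$ upper indices, in increasing order of level. Then move a unit from position $i$ to each of the $b$ lower indices, in decreasing order of level. Every transfer goes from a larger entry to a smaller one, so $\Theta$ is $\lambda$-bounded. In the last $b$ transfers the two entries differ by at least $2$, so the norm drops. Hence every term of $\Theta$ with exponent in $\mathcal S_n\lambda$, other than the initial one, has $i$-th level greater than $v$.

Take the linear combination of the $\Theta$ corresponding to $F^i_\lambda$, and let $F^i$ be its alternating part in the positions other than $i$. Define the other $F^j$ by equivariance. This tuple has the required leading vector.

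*Step 3: general $m$.* Given $v$, choose $a$ with $\pi_a(v-1)<\pi_a(v)$. Then $v\le k$ if and only if $\pi_a(v)\le k_a$. Moreover, $\phi^{v,p}$ is the vector $\phi^{\pi_a(v),p}$ attached to $(1,k_a,\pi_a\lambda)$, and $k_a\in\{0,1\}$. Step 2 realizes its $B_{\pi_a\lambda}$-multiples in $U_0^+(1,k_a)$. Multiplying by elements of the other $A(1,k_b)$, as in Proposition 4.3, realizes all its $B_\lambda$-multiples in $U_0^+(m,k)$.

The last assertion follows by induction on the shape. ∎

### 4.3. The two bounds

*Proof of Theorem 4.1.* *The upper bound.* Take $k=m$ and filter $A^m$ by shape. By (3) and Proposition 4.4, the subquotient of $M^{(m)}$ at $\lambda$ is a quotient of $B_\lambda$ in which $\sum_if_i$ vanishes for all $f\in D_\lambda^++D_\lambda^-$. Put $n'=n_0+\dots+n_m$. We use the following $n$ vectors:

- $(c_i^p)_i$ for $1\le p\le n'$;
- $\phi^{v,p}$ for $v>m$ and $0\le p<n_v$;
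- their mirror images for $v<0$ and $0\le p<n_v$, with entries $c_i^p\prod_{v<\lambda_j\le v+m}(c_i-c_j)$ for $\lambda_i\le v$ and zero elsewhere.

Their $B_\lambda$-span contains $(c_i^p)_i$ for every $p\ge1$. Indeed, dividing $T^p$ by $T\prod_{0\le\lambda_j\le m}(T-c_j)$ lets us clear the levels $0,\dots,m$ with the first family. Conditions (a) and (b) then let us clear the levels $m+1,m+2,\dots$ and $-1,-2,\dots$ with the other two. So the ideal generated by the $n$ sums of entries contains all power sums and has finite colength.

For $v>m$ put $K_v=n_{v-m}+\dots+n_{v-1}$, and for $v<0$ put $K_v=n_{v+1}+\dots+n_{v+m}$. The $n$ sums have degrees $1,\dots,n'$ and $K_v,\dots,K_v+n_v-1$. Either they form a regular sequence in the polynomial ring $B_\lambda$, or one of them is a nonzero constant. In both cases the quotient has Hilbert series
$$\begin{bmatrix}n'\\ n_0,\dots,n_m\end{bmatrix}_{qt}\ \prod_{v\notin[0,m],\ n_v>0}\begin{bmatrix}K_v+n_v-1\\ n_v\end{bmatrix}_{qt}.\tag{4}$$

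We claim that (4) equals $\sum(qt)^{\operatorname{inv}(a)}$, summed over the rearrangements $a\in\mathcal P_n^{(m)}$ of $\lambda$. This is the insertion argument used in type $A$ by N. Loehr [Loe]. The entries in $[0,m]$ may be arranged freely, which gives the multinomial coefficient.

A sequence with maximum $v>m$ is admissible if and only if it remains so after deleting all entries $v$, and each run of $v$'s directly follows one of the $K_v$ entries in $[v-m,v)$. According to its place, an inserted $v$ creates $0,\dots,K_v-1$ inversions. This gives the binomial coefficient. Symmetrically, each run of a minimum $v<0$ must directly precede an entry in $(v,v+m]$. The claim follows.

The bidegrees of $e_{m,\lambda}$ and of the product in (2) supply the remaining terms of qstat and tstat. So the sum in the theorem bounds $\operatorname{Cat}^{(m)}(G(r,1,n);q,t)$ coefficientwise. It remains to show that $\dim M^{(m)}\ge\binom{(m+1)n}{n}$.

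*The lower bound for $r=2$.* After inverting the $x_i$, the two ideals $\langle x_i\mp x_j,y_i\mp y_j\rangle$ are comaximal, with product $\langle c_i-c_j,u_i-u_j\rangle$. The space $P_m$ is spanned by the monomials of degrees $m,m+2,\dots$. Hence $A^{(m)}\subseteq A(m,m)=A^m$. So $M^{(m)}(B_n)$ maps onto $\widehat M^{(m)}(B_n)$, and Theorem 3.1 gives the bound.

*The lower bound for $r>2$.* Drop the factors $x^k$, so that all spaces lie in $\mathbb C[\mathbf c,\mathbf u^{\pm1}]$. Mark the objects for $r=2$ with a prime. Then $g_k(v)=g'_k(v)+(r-2)v_+$. Let
$$\tilde P_k=\bigoplus_v\mathbb C[c]\,u^vc^{g_k'(v)}(c-1)^{(r-2)v_+}\subseteq P_k'.$$
Let $\tilde R\subseteq R'$ be the symmetric part of $\tilde P_0^{\otimes n}$, and $\tilde A\subseteq A'$ the alternating part of $\tilde P_1^{\otimes n}$.

Filter by the degree in $\mathbf c$. Then $\operatorname{gr}\tilde R=R$ and $\operatorname{gr}\tilde A=A$. Vanishing to order $m$ is a homogeneous condition, so
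$$A^m\subseteq\operatorname{gr}(\tilde A^m)\subseteq A(m,m)=A^m.$$
Homogeneous generators of $A^m$ therefore lift to generators of $\tilde A^m$ over $\tilde R$. Every element of $(A')^m$ is carried into $\tilde A^m$ by a power of $\prod_i(1-c_i)\in1+R'_+$. So these lifts span $M^{(m)}(B_n)$, and $\dim M^{(m)}(G(r,1,n))\ge\dim M^{(m)}(B_n)$. ∎

*Proof of Corollary 4.2.* Here $d_i=ri$, $h=rn$, $N=r\binom{n+1}2-n$ and $N+N^*=rn^2$. We have
$$\operatorname{qstat}(a)-\operatorname{tstat}(a)=mn-r\sum_i a_i=r\sum_i b_i-mN.$$
Since $\sum_aq^{r\sum_i b_i}=\begin{bmatrix}(m+1)n\\ n\end{bmatrix}_{q^r}$ is palindromic of degree $rmn^2$, part (ii) follows. This gives (i), and (iv) for $r=2$. The surjection $M^{(m)}(B_n)\to\widehat M^{(m)}(B_n)$ is now bijective, so Theorem 3.1 gives (iii). ∎

## 5. The groups of type $D$

**Theorem 5.1.** *Let $m\ge1$.*

(i) *All parts of Conjecture 2.1 hold for $D_4$.*

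(ii) *For $n\ge5$ we have $\dim M^{(m)}(D_n)>\operatorname{Cat}^{(m)}(D_n)$, so all parts fail.*

(iii) $\dim M^{(1)}(D_5)=184$, *whereas* $\operatorname{Cat}^{(1)}(D_5)=182$.

We keep the notation of Section 4, with $r=2$. A polynomial fixed by the even sign changes is the sum of one that is even in every pair $z_i=(x_i,y_i)$ and one that is odd in every pair. Hence
$$R=A(0,0)\oplus A(0,1),\qquad A=A(1,0)\oplus A(1,1),\qquad A^{(m)}\subseteq A(m,0)\oplus A(m,1).$$
By Proposition 4.3, the last sum lies in $A^m$. So $A^m=A^{(m)}$, and Theorem 3.1 gives
$$\dim M^{(m)}(D_n)=\operatorname{Cat}^{(m)}(D_n)+\dim K,\qquad K=(A^m\cap\mathfrak mJ^{(m)})/R_+A^m.$$
We need one lemma to bound $K$ from above and one to detect its elements. Write $\bar A(m,k)$ for the space $A(m,k)$ in the $n-1$ pairs $z_2,\dots,z_n$.

**Lemma 5.2.** *We have $K=0$ for $n=4$, and $\dim K\le2$ for $n=5$ and $m=1$.*

*Proof.* By averaging, $K$ is spanned by sums $\sum x_iF^i$ and $\sum y_iF^i$ with $F^i\in J^{(m)}$ and $\sigma F^i=\operatorname{sgn}(\sigma)^mF^{\sigma(i)}$. We may assume that the summands are even in every pair or odd in every pair. Consider the first kind of sum; the second is treated in the same way with $U^+$.

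In the even case $(x_iF^i)_i\in U^-(m,0)$, so the sum vanishes in $K$ by (3) and Proposition 4.4.

In the odd case, let $\bar F$ be the restriction of $F^1$ to $z_1=0$. The intersection of $\langle z_1-z_j\rangle^m$ and $\langle z_1+z_j\rangle^m$ is their product. Hence
$$\bar F\in\bar A(m,2m+1)=\bar A(1,3)\,\bar A(1,2)^{m-1}.$$
If $\bar F=0$, then $(x_iF^i)_i\in U^-(m,1)$, and again the sum vanishes in $K$.

Next take $F^i=f(z_1,\dots,\hat z_i,\dots,z_n)\,a$ with $f\in\bar A(0,1)$ and $a\in A(m,0)$. The corresponding sum lies in $R_+A^m$. The resulting $\bar F$ span $\bar A(0,1)\bar A(1,2)^m$. It therefore suffices to show that $\bar A(0,1)\bar A(1,2)$ has codimension $0$ in $\bar A(1,3)$ for three pairs, and at most $1$ for four pairs.

For $w\in\{1,2,3\}$, write $\lambda=\lambda'+\lambda''$, where $\lambda_i'=1$ if $\lambda_i\ge w$ and $\lambda'_i=0$ otherwise. Then $e_{3,\lambda}=e_{1,\lambda'}e_{2,\lambda''}$. As in Proposition 4.3, products realize as leading coefficients all $B_\lambda$-multiples of
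$$\prod_{\lambda_i=w-1,\ \lambda_j=w}(c_j-c_i).$$
With at most four entries, one of these three products is empty unless $\lambda=(0,1,2,3)$. For this $\lambda$ we obtain the three differences of consecutive variables. The choice $w=0$ adds the variable $c_i$ of level $0$, since $e_{1,1}e_{2,-1}=c\,e_{3,0}$. Only the constants remain. ∎

The second lemma is a special case of the Atkinson–Sharma theorem on Birkhoff interpolation [AS].

**Lemma 5.3.** *Let $0=\beta_0\le\beta_1\le\cdots$ be integers. Let $X$ consist of the first $n$ integer pairs $(s,b)$ with $s\geq 0$ and $0\le b\le\beta_s$, in lexicographic order. Then the series $w^se^{bw}$, $(s,b)\in X$, form a basis of $\mathbb C[[w]]/\langle w^n\rangle$.*

*Proof.* Otherwise there is a nonzero real polynomial $f$ of degree less than $n$ such that $f(\partial_w)$ annihilates all these series at $w=0$. This means $f^{(s)}(b)=0$ for $(s,b)\in X$. Let $\bar s$ be the last row of $X$. Since $f^{(s)}(0)=0$ for $s\le\bar s$, we have $\deg f>\bar s$.

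Each column $b$ of $X$ is an interval starting in the first row $s$ with $\beta_s\ge b$. Rolle's theorem and induction on $s\le\bar s$ show that $f^{(s)}$ has at least $\#\{(s',b)\in X:b\le\beta_s\}-s$ zeros in $[0,\beta_s]$, counted with multiplicity. For $s=\bar s$ this is $n-\bar s$, which exceeds the degree. ∎

*Proof of Theorem 5.1.* (i) By Lemma 5.2, $M^{(m)}(D_4)=\widehat M^{(m)}(D_4)$. This gives parts (i), (iii) and (iv) of the conjecture, and part (iv) implies part (ii) by [St, Section 4].

(ii) Let $X_0$ be the set in Lemma 5.3 for $\beta=(0,2,4,6,\dots)$, and $X_1$ the set for $\beta=(0,3,5,7,\dots)$. For $\varepsilon=0,1$, put
$$a_\varepsilon=\det\big(x_j^{2s+\varepsilon-b}y_j^b\big)_{(s,b)\in X_\varepsilon,\ 1\le j\le n}\in A(1,\varepsilon).$$
We show that $a=a_1a_0^{m-1}$ is a nonzero element of $K$.

The rows of $a_1$ are given by $x$ and by odd monomials $\psi$ of degree at least $3$. Write $\psi=\rho x+\rho'y$ with $\rho,\rho'$ even and without constant term. Replace each such row by
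$$\psi(z_j)-\rho(z_1)x_j-\rho'(z_1)y_j .$$
By multilinearity, this changes $a_1$ by an element of $\mathfrak m\mathcal A$. The new rows vanish in the first column, so the new determinant is $x_1F$ for a minor $F$. The rows of this minor are odd in $z_j$ and vanish at $z_j=z_1$. So $F$ vanishes whenever $z_j=\pm z_l$ with $j\ne l$. Thus $a_1\in\mathfrak mJ^{(1)}$ and $a\in\mathfrak mJ^{(m)}$.

Suppose that $a\in R_+A^m$. Taking odd parts gives
$$a\in A(0,0)_+A(m,1)+A(0,1)A(m,0).$$
The element $a_0$ has minimal degree in $A(1,0)$, so the second summand lies in degrees at least $n+m\deg a_0$. The full rows of $X_0$ have lengths $1,3,5,\dots$, and those of $X_1$ have lengths $1,4,6,\dots$. For $n\ge5$ this gives $\sum_{X_1}s<\sum_{X_0}s$, that is, $\deg a_1<n+\deg a_0$. Hence $a\in A(0,0)_+A(m,1)$.

Now substitute $y_j=x_je^{w_j}$, where $w_j=x_j^2$. Every element of $A(m,1)=A(1,1)A(1,0)^{m-1}$ becomes
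$$x_1\cdots x_n\prod_{i<j}(w_j-w_i)^m$$
times a power series. The constant term of this series is a linear functional which vanishes on $A(0,0)_+A(m,1)$. Its value on $a$ is a product of determinants of Taylor coefficients of the series $w^se^{bw}$, and these determinants are nonzero by Lemma 5.3. This is a contradiction.

(iii) For $n=5$, the element $a_1$ has bidegree $(7,6)$. Interchanging $\mathbf x$ and $\mathbf y$ gives a second, independent element of $K$. Lemma 5.2 now gives $\dim K=2$. ∎

## 6. Counterexamples from rational Cherednik algebras

The number $\operatorname{Cat}^{(m)}(W)$ is a polynomial of degree $\ell$ in $m$. For four exceptional groups the number of generators grows faster.

**Theorem 6.1.** *For all $m\ge1$,*
$$\dim M^{(m)}(W)\ge\binom{m+5}{5}\ \text{ for }W=H_3,H_4,\qquad\dim M^{(m)}(W)\ge\binom{m+11}{11}\ \text{ for }W=E_7,E_8.$$
*Thus Conjecture 2.1 fails for these groups for all large $m$. For $H_3$ it fails for all $m\ge25$.*

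The main step is the following proposition. The parity obstruction in its proof is the one behind E. Opdam's nontrivial permutation of the characters of these groups; see [BC].

**Proposition 6.2.** *For $W=H_3$ or $E_7$, the module $\bigoplus_mA^{(m)}$ is not finitely generated over $\mathcal R=R\oplus A\oplus A^2\oplus\cdots$.*

*Proof.* Both groups contain $-1$, with determinant $-1$. So every bihomogeneous element of $A$ has odd *weight* $\deg_{\mathbf x}-\deg_{\mathbf y}$. Both groups also have an irreducible representation $\tau$, of dimension $4$ or $512$, whose character vanishes on reflections. Put $\Delta=\prod_{\alpha>0}\alpha(\mathbf x)$, and consider the quasi-invariants
$$\begin{aligned}Q_m&=\{f\in\mathbb C[\mathbf x]:\ \alpha^{2m}\mid f-s_\alpha f\text{ for all }\alpha\},\\
\mathbf Q_m&=\{\varphi\in\mathbb C[\mathbf x]\otimes\tau:\ \alpha^{2m}\mid\varphi-(1\otimes s_\alpha)\varphi\text{ for all }\alpha\}.\end{aligned}$$

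We use two results on the rational Cherednik algebra $\mathsf H_m$ with integer parameter $m\ge0$. First, $\mathsf H_m$ is simple [BEG1, Theorem 3.1]. Second, it acts on $\mathbf Q_m$ by Dunkl operators, for any representation in place of $\tau$, and for irreducible $\tau$ this module is standard [BC].

So $\mathbf Q_m$ is free over $\mathbb C[\mathbf x]$ on a $W$-stable space of generators of a single degree. Their determinant is a scalar multiple of $\Delta^{m\dim\tau}$, so this degree is $mN$. Put $E_m=\mathbf Q_m^W=(Q_m\otimes\tau)^W$, and define the weight on $E_m$ to be the degree minus $mN$. Every irreducible representation occurs in $\mathbb C[\mathbf x]$ in degree at most $N$. Hence
$$\text{the least weight in }E_m\text{ lies between }0\text{ and }N.\tag{5}$$

The determinantal part of $\mathbf Q_{m+1}$ is $\Delta E_m$. Let $\mathbf e$ and $\mathbf e_-$ be the trivial and determinantal idempotents. Simplicity of $\mathsf H_{m+1}$ gives
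$$E_{m+1}=\mathbf e\mathsf H_{m+1}\mathbf e_-\Delta\,E_m.$$
On invariants, the elements of $\mathbf e\mathsf H_m\mathbf e$ and of $\mathbf e\mathsf H_{m+1}\mathbf e_-\Delta$ act as invariant differential operators that do not depend on $\tau$. Using the regular representation, we see that they map $Q_m$ to $Q_m$ and to $Q_{m+1}$, respectively. Their principal symbols include all bihomogeneous elements of $R$ and of $\Delta A$, respectively.

Let $\mathcal C_m$ be the space of invariant differential operators mapping $\mathbb C[\mathbf x]$ into $Q_m$, filtered by order. We claim that $\operatorname{gr}\mathcal C_m\subseteq\Delta^mA^{(m)}$. For each root this is a question in the one variable $x=\alpha$. There, the image of the operator must not involve $x,x^3,\dots,x^{2m-1}$. A homogeneous operator has the form $x^df(x\partial)$ or $f(x\partial)\partial^d$ with $d\ge0$. The condition forces $f$ to have at least $m-d/2$ roots in the first case and at least $m$ roots in the second. In both cases the symbol lies in $x^m\langle x,y\rangle^m$, which proves the claim.

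Suppose that the proposition is false. Then the $\mathcal R$-submodule $\bigoplus_m\Delta^{-m}\operatorname{gr}\mathcal C_m$ is finitely generated. Choose a finite-dimensional graded space $E^\circ$ generating $E_0$ over $\mathbb C[\mathbf x]^W$. Then $E_m=\mathcal C_mE^\circ$ inherits a filtration, and $\mathcal E=\bigoplus_m\operatorname{gr}E_m$ is a finitely generated $\mathcal R$-module, compatibly with weights.

Choose finitely many bihomogeneous generators of $\mathcal R$, each lying in $R$ or in $A$. Those of negative weight act nilpotently on $\mathcal E$, since $\mathcal E$ has no negative weights. The remaining generators from $A$ have weight at least $1$, by parity. So the least weight in $E_m$ is at least $m$ minus a constant. This contradicts (5). ∎

*Proof of Theorem 6.1.* At a point $z\in V\oplus V^*$, the ideal $\mathcal A$ agrees locally with the corresponding ideal for the stabilizer $W_z$, which is a parabolic subgroup. To see this, multiply a $W_z$-determinantal polynomial by a polynomial that is $1$ at $z$ and $0$ at the other points of the orbit, to high order. Then antisymmetrize and apply Krull's intersection theorem. The number of generators cannot increase under localization, so it suffices to treat $H_3$ and $E_7$.

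The normalization $\bigoplus_m\overline{\mathcal A^m}$ of the Rees algebra is finite over $\mathcal R$. By Proposition 6.2, some $F\in A^{(k)}$ does not lie in the integral closure $\overline{\mathcal A^k}$. Let $\mathfrak p$ be a minimal prime of $(\overline{\mathcal A^k}:F)$, of height $d$. It is an associated prime of $S/\overline{\mathcal A^k}$.

A theorem of S. McAdam [HS, Theorem 5.4.6] states that the analytic spread of an ideal at such a prime of a regular ring equals the height of the prime. So the fiber cone of $\mathcal A_{\mathfrak p}$ has dimension $d$, and
$$\dim M^{(m)}(W)\ge\binom{m+d-1}{d-1}.$$

We have $A^{(k)}\subseteq\mathcal A^k$ in type $A$ by [Hai1, Corollary 3.8.3], and in type $D$ by Section 5. The same then holds for products of such groups. So no point of $V(\mathfrak p)$ has a stabilizer of this kind.

For $E_7$, only the stabilizers $E_6$ and $E_7$ remain, and $d\ge12$. For $H_3$, only $I_2(5)$ and $H_3$ remain, and $d\ge4$. By the dihedral theorem of [St], the number of generators at a point of type $I_2(5)$ is quadratic in $m$. This is incompatible with $d\geq4$. Hence $V(\mathfrak p)$ is the origin and $d=6$.

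Finally, $\operatorname{Cat}^{(m)}(H_3)=(m+1)(5m+1)(5m+3)/3$ is smaller than $\binom{m+5}5$ for $m\ge25$. ∎

## Appendix. A direct check in type $D_5$

The failure of Conjecture 2.1(ii) for $D_5$ and $m=1$ can be seen without Sections 3 and 4. Write $[k]$ for the $k$-dimensional irreducible representation of the group $SL_2$ that mixes $\mathbf x$ and $\mathbf y$.

The part of $A$ of odd degree is $\bigwedge^5([2]\oplus[4]\oplus[6]\oplus\cdots)$. It starts with $A_{11}=[4]$, and
$$A_{13}=\Big({\textstyle\bigwedge^2}[4]\otimes[6]\Big)\oplus[2]$$
contains $[2]$ twice. The degree $13$ part of $R_+A$ is a quotient of $R_2\otimes A_{11}=[3]\otimes[4]$, which contains $[2]$ once. So $[2]$ occurs in $M^{(1)}(D_5)$.

However, the odd part of the conjectured character is $q^{-15}\begin{bmatrix}8\\3\end{bmatrix}_{q^2}$. This is the character of $[16]\oplus[12]\oplus[10]\oplus[8]\oplus[6]\oplus[4]$, which does not contain $[2]$.
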